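\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newenvironment{proof}{{\it Proof.}}{\hfill $\square$ \vskip 4mm}
\def\End{{\rm End}}
\def\END{{\rm END}}
\def\Trd{{\rm Trd}}
\def\Tr{{\rm Tr}}
\def\tr{{\rm tr}}
\def\ini{{\rm in}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\ot{\otimes}
\def\lan{\langle}
\def\ran{\rangle}

\begin{document}
\title{On commutators in division algebras and descent theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper deals with additive commutators in central division algebras.
In a central simple algebra, every commutator $[x,y]=xy-yx$ has reduced trace
zero. For matrix algebras the converse was proved by Shoda \cite{Shoda} in
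characteristic zero, and by Albert and Muckenhoupt \cite{AM} over any field.
It fails for matrices over commutative rings \cite{RR}. Amitsur and Rowen
\cite{AR} showed that an element of reduced trace zero in a central simple
algebra is a sum of two commutators, and that one commutator is enough if the
element is not central and the algebra is not a division algebra. This leaves
the following problem, which to our knowledge has remained open:
{\it is every element of reduced trace zero in a central division algebra a
commutator?}

We prove that the answer is negative. {\it In every characteristic, and in every
degree that is not squarefree, there is a central division algebra with a
non-central element of reduced trace zero that is not a commutator.} For instance,
let $a,b,u,v$ be independent variables, and consider the division algebra over
${\mathbb C}(a,b,u,v)$ with generators $x,y$ and relations $x^4=a$, $y^4=b$,
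$yx=ixy$. Then
$$ux^2+vy^2+uv\,x^2y^2$$
is not a commutator.

We describe our construction in the language of Caenepeel, D\u{a}sc\u{a}lescu and
N\u{a}st\u{a}sescu \cite{CDN}, who study gradings on matrix algebras as twisted
forms of good gradings. For a finite abelian group $H$, they show that the forms
of the good grading on $\End_k(kH)$ correspond to the Galois extensions $L/k$
with group $H$. In the good grading, the regular representation of $H$ spans a
commutative graded subalgebra complementary to the diagonal, and this subalgebra
can be used to write the traceless diagonal matrices as commutators. If we also
admit forms that are not matrix algebras, then it can happen that no such
complement descends. Twisting once more, we obtain a division algebra in which
the missing complement obstructs the equation $[x,y]=z$.

The division algebras themselves are not new. They are the generic abelian crossed
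products of Amitsur and Saltman \cite{AS}, and the use of initial terms to
control their subfields goes back to Amitsur \cite{Amitsur}. The existence of
a complement is familiar from the theory of decomposability and of nicely
semiramified algebras \cite{JW,TW}. Our contribution is the link between this
condition and commutators, together with the results in small degree.

Section \ref{se:2} collects what we need about descent and reduced traces. In
Section \ref{se:3} we determine when a form of the good grading has a complement.
The main theorem is proved in Section \ref{se:4}. It also shows that the generic
traceless matrix is not a commutator in the generic division algebra, and it
provides finite dimensional simple Lie algebras of bracket width two. In
Section \ref{se:5}, where small characteristics are excluded, we prove that the
answer is positive in degrees $2$, $3$ and $6$. In degree $4$ we give a
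complete criterion, in terms of a quadratic form of dimension $12$. We do not
settle the squarefree degrees with a prime factor $p\geq 5$. We show that a
positive answer in degree $p$ would imply that all division algebras of degree
$p$ in characteristic $p$ are cyclic.

\section{Descent theory}\label{se:2}
We refer to \cite{KMRT} and \cite{Saltman} for central simple algebras, and to
\cite{EKM} for quadratic forms.\\
Let $K'/K$ be a field extension. A $K$-algebra $A$, possibly graded, is a
{\it form} of a $K'$-algebra $A'$ if $K'\ot_KA\cong A'$. If $K'/K$ is Galois, then
the forms of $A'$ are the fixed algebras of the semilinear actions of the Galois
group on $A'$. The central simple algebras of degree $n$ are the forms of
${\rm M}_n$, and every construction on ${\rm M}_n$ that is equivariant under
${\rm PGL}_n$ descends to them.

In particular the trace descends to the reduced trace $\Trd$, which is compatible
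with extension of scalars. The symmetric bilinear form $(a,b)\mapsto\Trd(ab)$ is
nondegenerate, and orthogonality will always refer to this form. If $D$ is a
central division $K$-algebra of degree $n$, then every maximal subfield $E$ has
degree $n$ over $K$, and $\Trd$ restricts to $\Tr_{E/K}$ on $E$. The following
observation is classical.

\begin{lemma}\label{le:crit}
Let $D$ be a central division $K$-algebra and $z\in D$. If $z=[x,y]$, then $z$ is
orthogonal to every maximal subfield containing $x$. Conversely, if $z$ is
orthogonal to a maximal subfield that is separable over $K$, then $z$ is a
commutator.
\end{lemma}

\begin{proof}
We have $\Trd([x,y]c)=\Trd(y[c,x])$ for all $c\in D$. Hence $[x,D]$ is the
orthogonal of the centralizer of $x$, and the first statement follows. A separable
maximal subfield can be written as $K(x)$, and it is then the centralizer of $x$.
This gives the second statement.
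\end{proof}

Let $L/k$ be a Galois field extension with group $H$ of order $n$, and let
$f:H\times H\to L^*$ be a normalized $2$-cocycle. The crossed product
$$\Delta(L,H,f)=\bigoplus_{\sigma\in H}Lu_\sigma,\qquad
u_\sigma\ell=\sigma(\ell)u_\sigma,\qquad u_\sigma u_\tau=f(\sigma,\tau)u_{\sigma\tau},$$
is central simple of degree $n$ over $k$. This construction identifies
$H^2(H,L^*)$ with the relative Brauer group ${\rm Br}(L/k)$. Thus the
{\it exponent} of $\Delta(L,H,f)$, which is its order in the Brauer group, equals
the order of the class of $f$.

In Section \ref{se:5} we also need two results on quadratic forms over a field $K$
of characteristic different from $2$; see \cite[Sections 17 and 18]{EKM}.
\begin{enumerate}
\item ({\it Springer}) An anisotropic quadratic form stays anisotropic over every
extension of odd degree.
\item ({\it Amer--Brumer}) Two quadratic forms $q_1,q_2$ on the same space have a
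common nontrivial zero if and only if $q_1+Tq_2$ is isotropic over $K(T)$.
\end{enumerate}
Together they show that two quadratic forms with a common nontrivial zero over an
extension of odd degree have one over $K$.

\section{Forms of a good grading}\label{se:3}
From now on
$$H=\lan\sigma_1\ran\times\cdots\times\lan\sigma_m\ran$$
is a finite abelian group of order $n>1$, with unit $e$, and $\sigma_i$ has order
$n_i$. The algebra $\End_k(kH)$ has the good grading $\END_k(kH)$, in which the
matrix unit $e_{\sigma,\tau}$ has degree $\sigma\tau^{-1}$. Its identity component
consists of the diagonal matrices.

Let $L/k$ be a Galois field extension with group $H$, and write $\Tr=\Tr_{L/k}$.
We grade $A=\Delta(L,H,f)$ by putting $A_\sigma=Lu_\sigma$. Observe that every
nonzero homogeneous element of $A$ is invertible. For $f=1$ this is the
grading constructed in \cite[Section 4]{CDN}.

\begin{lemma}\label{le:form}
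The graded algebra $A$ is a form of $\END_L(LH)$. The reduced trace of $A$ vanishes
on $A_\sigma$ for $\sigma\neq e$, and equals $\Tr$ on $A_e=L$.
\end{lemma}

\begin{proof}
View $A$ as a graded right $L$-vector space with basis $(u_\sigma)$. Left
multiplication gives a graded algebra map $A\ot_kL\to\END_L(A)$. It is bijective,
because $A\ot_kL$ is simple and both sides have dimension $n^2$. An element of
$A_\sigma$ with $\sigma\neq e$ is sent to a matrix with zero diagonal, and
$\ell\in L$ is sent to the diagonal matrix with entries $\sigma^{-1}(\ell)$.
\end{proof}

\subsubsection*{Complements}
By a {\it complement} in an $H$-graded $k$-algebra we mean a commutative graded
subalgebra $B$ such that each $B_\sigma$ is spanned over $k$ by one invertible
element. The left multiplications by the elements of $H$ span a complement in
$\END_k(kH)$. We now decide when a form of this grading still has one.

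\begin{proposition}\label{pr:comp}
For $A=\Delta(L,H,f)$ the following are equivalent:
\begin{enumerate}
\item $A$ has a complement;
\item there exist pairwise commuting nonzero elements $w_i\in A_{\sigma_i}$,
$1\leq i\leq m$;
\item $f$ is cohomologous to a symmetric cocycle with values in $k^*$.
\end{enumerate}
If they hold, then $A$ is a tensor product of cyclic algebras of degrees
$n_1,\ldots,n_m$, so the exponent of $A$ divides the exponent of $H$.
\end{proposition}

\begin{proof}
It is clear that 1 implies 2. Assume 2. The element $b_i=w_i^{n_i}\in L^*$ commutes
with all the $w_j$, so it is fixed by $H$ and lies in $k^*$. Replace the $u_\sigma$
by the products $w_1^{a_1}\cdots w_m^{a_m}$, with $0\leq a_i<n_i$. The new cocycle
is symmetric, and its values are products of the $b_i$. This proves 3. If $f$ is
symmetric with values in $k^*$, then $\bigoplus_\sigma ku_\sigma$ is a complement, so
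3 implies 1.\\
Finally, let $L_i$ be the subfield of $L$ fixed by all $\sigma_j$ with $j\neq i$.
Then $L_i$ and $w_i$ generate a cyclic algebra of degree $n_i$ over $k$. These $m$
central simple subalgebras commute with each other, and comparing dimensions shows
that their tensor product is $A$.
\end{proof}

\subsubsection*{The noncyclic case}
If $H$ is cyclic, then we can take $m=1$, and a complement always exists. For all
other groups the situation is different. The argument below is the usual
construction of a generic cocycle, see \cite{Rosset,Saltman}.

\begin{proposition}\label{pr:exist}
Let $k_0$ be any field. There exist an extension $k$ of $k_0$ and a crossed product
$A=\Delta(L,H,f)$ over $k$ of exponent $n$. If $H$ is not cyclic, then $A$ has no
complement.
\end{proposition}

\begin{proof}
Let $I$ be the augmentation ideal of $\Z H$, and choose an exact sequence
$$0\to M\to(\Z H)^r\to I\to0$$
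with $r\geq2$. Then $\Q\ot M$ contains a copy of $\Q H$, so $H$ acts faithfully on
$M$. Moreover $H^2(H,M)\cong H^1(H,I)\cong\Z/n\Z$.\\
Let $L$ be the field of fractions of the group algebra $k_0[M]$, and put $k=L^H$.
The ring $k_0[M]$ is factorial, with group of units $k_0^*\times M$. Hence
$L^*/(k_0^*\times M)$ is a free abelian group with a basis permuted by $H$, and its
first cohomology group is zero. It follows that $H^2(H,M)\to H^2(H,L^*)$ is
injective, and we let $f$ represent the image of a generator. If $H$ is not cyclic,
then its exponent is smaller than $n$, and Proposition \ref{pr:comp} applies.
\end{proof}

\section{Non-commutators and descent theory}\label{se:4}
We fix $A=\Delta(L,H,f)$, and use its grading to construct a twisted form of $A$.
Let $\pi:\Z^m\to H$ send the $i$th unit vector to $\sigma_i$, and put
$\Gamma={\rm Ker}(\pi)$. Take variables $t_1,\ldots,t_m$, write
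$t^\gamma=t_1^{\gamma_1}\cdots t_m^{\gamma_m}$ and $s_i=t_i^{n_i}$, and consider the
$\Z^m$-graded subrings
$$R=\bigoplus_{\gamma\in\Z^m}A_{\pi(\gamma)}t^\gamma,\qquad
C=\bigoplus_{\gamma\in\Gamma}kt^\gamma=k[s_1^{\pm1},\ldots,s_m^{\pm1}]$$
of $A[t_1^{\pm1},\ldots,t_m^{\pm1}]$. We define
$$K=k(s_1,\ldots,s_m),\qquad K'=k(t_1,\ldots,t_m),\qquad D=K\ot_CR.$$
For $\sigma\in H$, let $\gamma(\sigma)$ be the element of $\pi^{-1}(\sigma)$ whose
$i$th coordinate lies in $\{0,\ldots,n_i-1\}$ for all $i$. As $\ell$ runs through a
$k$-basis of $L$, the elements $\ell u_\sigma t^{\gamma(\sigma)}$ form a $C$-basis of
$R$, which we call the {\it standard basis}. They also form a $K'$-basis of
$K'\ot_kA$, so that
$$K'\ot_KD\cong K'\ot_kA.$$
Therefore $D$ is central simple of degree $n$ over $K$, and on $R$ we have
\begin{equation}\label{eq:trace}
\Trd_D\Bigl(\sum_\gamma a_\gamma t^\gamma\Bigr)=\sum_\gamma\Trd_A(a_\gamma)t^\gamma .
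\end{equation}
When $k$ contains a primitive $n$th root of unity, this is Galois descent. The
character group of $H$ is then the Galois group of $K'/K$, it acts on $A$ through the
grading, and $D$ is the fixed algebra of the resulting descent datum on $K'\ot_kA$.

Order $\Z^m$ lexicographically. The {\it initial term} $\ini(r)$ of a nonzero $r\in R$
is its nonzero homogeneous component of least degree. Nonzero homogeneous
elements are invertible, so $R$ is a domain and
$$\ini(rr')=\ini(r)\,\ini(r').$$
Being a finite dimensional domain, $D$ is a division algebra.

\begin{lemma}\label{le:init}
If $E$ is a $K$-subspace of $D$ of dimension $d$, then $E\cap R$ contains $d$ nonzero
elements whose initial terms are linearly independent over $C$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Coordinates are taken with
respect to the standard basis. Since this basis is homogeneous, a coordinate that
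vanishes on $r\in R$ vanishes on all homogeneous components of $r$.\\
Choose a nonzero $r_1\in E\cap R$, and a coordinate that does not vanish on
$\ini(r_1)$. Its kernel $E'$ in $E$ has dimension $d-1$. Choose
$r_2,\ldots,r_d\in E'\cap R$ with independent initial terms. Our coordinate vanishes on
$\ini(r_2),\ldots,\ini(r_d)$, so $\ini(r_1),\ldots,\ini(r_d)$ are independent.
\end{proof}

We call $z_0\in L$ {\it admissible} if $\Tr(z_0)=0$, while $\Tr(z_0L')\neq0$ for every
field $L'$ with $k\subsetneq L'\subseteq L$.

\begin{lemma}\label{le:adm}
If $H$ is not cyclic, then $L\setminus k$ contains an admissible element.
\end{lemma}

\begin{proof}
The field $k$ is infinite, since it has a noncyclic Galois extension, and $n\geq4$.
There are finitely many intermediate fields $L'\neq k$. For each of them,
$\{z\in L~|~\Tr(zL')=0\}$ has codimension $[L':k]\geq2$ in $L$. So it is a proper
subspace of the hyperplane ${\rm Ker}(\Tr)$, and the same holds for
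$k\cap{\rm Ker}(\Tr)$. Finitely many proper subspaces do not cover this hyperplane.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{th:main}
Let $A$, $R$ and $D$ be as above.
\begin{enumerate}
\item If $A$ has no complement, and the initial term of $z\in R$ is an admissible
element of $L$, then $z$ is not a commutator in $D$.
\item Assume that the characteristic of $k$ does not divide $n$. Then $A$ has a
complement if and only if every element of $L$ of trace zero is a commutator in $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Write $z_0=\ini(z)$, an element of degree $0$, and suppose that $z$ is a commutator.
By Lemma \ref{le:crit}, $z$ is orthogonal to a maximal subfield $E$ of $D$. For
$\gamma\in\Z^m$, let $B_\gamma$ consist of $0$ and of the initial terms of degree $\gamma$
of elements of $E\cap R$. This is a $k$-subspace of $A_{\pi(\gamma)}t^\gamma$. As initial
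terms are multiplicative, $B=\bigoplus_\gamma B_\gamma$ is a commutative graded subring of
$R$ containing $C$. In particular $B_0$ is a field between $k$ and $L$.\\
Let $a\in B_0$ be nonzero, say $a=\ini(r)$ with $r\in E\cap R$. The component of degree $0$
of $zr$ is $z_0a$. By (\ref{eq:trace}) and Lemma \ref{le:form}, the constant term of
$\Trd(zr)$ is $\Tr(z_0a)$. But $\Trd(zr)=0$. Thus $\Tr(z_0B_0)=0$, and admissibility gives
$$B_0=k.$$
If $b\in B_\gamma$ is nonzero, then multiplication by $b^{n-1}t^{-n\gamma}\in B$ maps
$B_\gamma$ injectively into $B_0$. Hence $\dim_kB_\gamma\leq1$ for all $\gamma$. Since
$t^\delta B_\gamma=B_{\gamma+\delta}$ for $\delta\in\Gamma$, two homogeneous elements of $B$
whose degrees are congruent modulo $\Gamma$ are dependent over $C$.\\
By Lemma \ref{le:init}, $B$ contains $n$ homogeneous elements that are independent over
$C$. Their degrees must represent all $n$ cosets of $\Gamma$, so $B_\gamma\neq0$ for every
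$\gamma$. Taking for $\gamma$ the unit vectors, we find nonzero $w_i\in A_{\sigma_i}$ with
$w_it_i\in B$. The $w_i$ commute, so $A$ has a complement by Proposition \ref{pr:comp}.
This is a contradiction.

2. If $A$ has no complement, then $H$ is not cyclic, and we apply Lemma \ref{le:adm} and
part 1. Conversely, let $\bigoplus_\sigma kw_\sigma$ be a complement. Then
$$E=\bigoplus_{\sigma\in H}Kw_\sigma t^{\gamma(\sigma)}$$
is a subfield of $D$ of degree $n$. It is spanned by elements whose $n$th powers lie in
$K$, so it is separable over $K$. By (\ref{eq:trace}) and Lemma \ref{le:form}, every
element of $L$ of trace zero is orthogonal to $E$, and Lemma \ref{le:crit} finishes the
proof.
\end{proof}

\begin{corollary}\label{co:main}
Let $k_0$ be a field, and let $n$ be a positive integer that is not squarefree. There exist
an extension $K$ of $k_0$, a central division $K$-algebra $D$ of degree $n$, and a
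non-central element of $D$ of reduced trace zero that is not a commutator.
\end{corollary}

\begin{proof}
Choose a prime $p$ such that $p^2$ divides $n$. The group $H=C_p\times C_{n/p}$ has order
$n$ and is not cyclic. Take $A$ as in Proposition \ref{pr:exist}, take $z=z_0$ as in
Lemma \ref{le:adm}, and apply Theorem \ref{th:main}.
\end{proof}

Next we show that, in these degrees, a traceless matrix cannot be written as a commutator
by means of noncommutative rational expressions. Let ${\rm UD}(k_0,n)$ be the division
algebra generated over $k_0$ by generic $n\times n$ matrices $X_1,\ldots,X_r$, where $r\geq2$.

\begin{corollary}\label{co:generic}
If $n$ is not squarefree and is invertible in $k_0$, then $Z=X_1-\frac1n\Trd(X_1)$ is not a
commutator in ${\rm UD}(k_0,n)$.
\end{corollary}

\begin{proof}
The algebra ${\rm UD}(k_0,n)$ is obtained from the ring of generic matrices by inverting
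its nonzero central elements. If $Z$ is a commutator, we therefore have
$$c^2Z=[F,G],$$
where $c,F,G$ are noncommutative polynomials in the $X_i$, and $c$ is a nonzero scalar matrix.
Take $D$ and $z_0$ as in the proof of Corollary \ref{co:main}. Extending scalars to a
splitting field, we see that the identity holds when the $X_i$ are replaced by any
$d_i\in D$, and that $c$ defines a nonzero polynomial function $D^r\to K$.\\
The set $S$ of linear combinations of the standard basis with coefficients in $s_1k[s_1]$
is Zariski dense in $D$, and its elements only have components of positive degree. So we can
choose $d_1\in z_0+S$ and $d_2,\ldots,d_r\in D$ with $c(d_1,\ldots,d_r)\neq0$. Then
$d_1-\frac1n\Trd(d_1)$ is a commutator in $D$. By (\ref{eq:trace}) it lies in $R$ and has
initial term $z_0$, contradicting Theorem \ref{th:main}.
\end{proof}

\begin{remark}\rm
The {\it bracket width} of a perfect Lie algebra is the least $w$ such that every element is
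a sum of $w$ brackets. Complex simple Lie algebras of finite dimension have width one
\cite{Brown}; see \cite{DKR} for the history of the subject and for infinite dimensional simple
Lie algebras of larger width. If $n$ is invertible in $k_0$, then the elements of reduced
trace zero in the algebra $D$ of Corollary \ref{co:main} form a simple Lie algebra, which is a
form of ${\mathfrak{sl}}_n$. Its width is at most two by \cite{AR}, hence exactly two.
\end{remark}

\begin{remark}\rm
A large exponent is only one way to exclude a complement. There is a division algebra $A$ of
degree $8$ and exponent $2$, in characteristic zero, that is not a tensor product of quaternion
algebras \cite{ART}. By \cite{Rowen} it is a crossed product with group $H=C_2^3$, and by
Proposition \ref{pr:comp} it has no complement. The corresponding algebra $D$ is the crossed
product of $LK/K$ with cocycle
$f(\sigma,\tau)t^{\gamma(\sigma)+\gamma(\tau)-\gamma(\sigma\tau)}$. The square of the second
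factor is a coboundary. Hence $D$ is a counterexample of exponent $2$.
\end{remark}

\begin{example}\label{ex:symbol}\rm
Let $n=n_1n_2$ with $\gcd(n_1,n_2)>1$, and assume that $k_0$ contains a primitive $n$th root of
unity $\omega$. Let $k=k_0(a_0,b_0)$ be a rational function field, and let $A$ be the symbol
algebra given by
$$X^n=a_0,\qquad Y^n=b_0,\qquad YX=\omega XY.$$
It is well known that $A$ has exponent $n$. The elements $\alpha=X^{n_1}$ and $\beta=Y^{n_2}$
commute and generate a Kummer extension $L$ of degree $n$. Conjugation by $X$ and $Y$ induces
generators $\sigma_1,\sigma_2$ of its Galois group $H\cong C_{n_1}\times C_{n_2}$. So $A$ is a
crossed product of $L/k$, and it has no complement. Put
$$z_0=\sum\alpha^i\beta^j\qquad(0\leq i<n_2,\quad 0\leq j<n_1,\quad (i,j)\neq(0,0)).$$
Every intermediate field of $L/k$ is spanned by monomials in $\alpha,\beta$, and
$\Tr(z_0\alpha^{-i}\beta^{-j})=n$ for each pair $(i,j)$ in the sum. Hence $z_0$ is admissible.\\
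Now write $x=Xt_1$, $y=Yt_2$, $a=x^n$, $b=y^n$, $u=s_1^{-1}$ and $v=s_2^{-1}$. Then
$K=k_0(a,b,u,v)$, and $D$ is the symbol algebra with $x^n=a$, $y^n=b$, $yx=\omega xy$. We conclude
that
$$z_0=\sum(ux^{n_1})^i(vy^{n_2})^j$$
is not a commutator in $D$. For $n_1=n_2=2$ this is the element displayed in the Introduction.
\end{example}

\begin{example}\rm
Roots of unity are not needed. Every abelian group with two generators is the Galois group of a
maximal subfield of a central division $\Q$-algebra \cite{Schacher}, and over $\Q$ the exponent of
a division algebra equals its degree. So there are counterexamples with centre $\Q(s_1,s_2)$ in
every degree that is not squarefree. For $n=4$, take $L=\Q(i,\sqrt3)$, which has local degree $4$
at the primes $2$ and $3$. Let $A$ have invariant $1/4$ at $2$, invariant $3/4$ at $3$, and no
other ramification. Then $L$ is a maximal subfield of $A$, and $i+\sqrt3+i\sqrt3$ is not a
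commutator in $D$.
\end{example}

\section{Small degrees}\label{se:5}
In this section $K$ is any field of characteristic different from $2$, and $D$ is any central
division $K$-algebra.

\subsubsection*{Degrees 2, 3 and 6}
If $D$ is a quaternion algebra and $\Trd(z)=0$, then $z$ is orthogonal to some nonzero pure
quaternion $a$. It is then orthogonal to $K(a)$, so it is a commutator. In degree $3$ we can treat
two elements at the same time.

\begin{lemma}\label{le:three}
Assume that ${\rm char}(K)\neq2,3$ and that $D$ has degree $3$. Any two elements $z_1,z_2\in D$
of reduced trace zero are orthogonal to a common maximal subfield.
\end{lemma}

\begin{proof}
Let $W$ be the orthogonal of $\{1,z_1,z_2\}$, and consider the quadratic forms
$q_i(x)=\Trd(z_ix^2)$ on $W$. Over a cubic splitting field, $z_1$ and $z_2$ become matrices. After
a further extension of degree $1$ or $3$, the cubic form $\det(v,z_1v,z_2v)$ has a nontrivial
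zero $v$. Let $\lambda$ be a nonzero linear form vanishing on $v$, $z_1v$ and $z_2v$. The matrix
$v\ot\lambda$ is orthogonal to $1,z_1,z_2$ and has square zero. So $q_1$ and $q_2$ have a common
nontrivial zero over an extension of odd degree, and therefore they have one in $W$, say $x$.
As $\Trd(x)=0$, we have $x\notin K$. The maximal subfield $K+Kx+Kx^2$ is orthogonal to $z_1$
and $z_2$.
\end{proof}

\begin{theorem}
If ${\rm char}(K)\neq2,3$ and $D$ has degree $2$, $3$ or $6$, then every $z\in D$ of reduced trace
zero is a commutator.
\end{theorem}

\begin{proof}
By Lemmas \ref{le:crit} and \ref{le:three}, only degree $6$ remains. Write $D=D_2\ot D_3$, with
$D_i$ of degree $i$. Choose a nonzero pure quaternion $a\in D_2$ such that $a\ot1$ is orthogonal
to $z$. Define $z_1,z_2\in D_3$ by
$$\Trd_{D_3}(z_1c)=\Trd_D(z(1\ot c)),\qquad\Trd_{D_3}(z_2c)=\Trd_D(z(a\ot c))$$
for all $c\in D_3$. Both have reduced trace zero, so they are orthogonal to a maximal subfield $E$
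of $D_3$. Then $K(a)\ot E$ is a separable maximal subfield of $D$ orthogonal to $z$.
\end{proof}

\subsubsection*{Degree 4}
Let $D$ have degree $4$. An element $a\in D$ is called {\it square-central} if $a\notin K$ and
$a^2\in K$. Such an element has reduced trace zero.

\begin{lemma}\label{le:square}
If $\Trd(z)=0$ and $z$ is orthogonal to a square-central element $a$, then $z$ is a commutator.
\end{lemma}

\begin{proof}
The centralizer $D'$ of $F=K(a)$ is a quaternion algebra over $F$. There is $z'\in D'$ such that
$\Trd_D(zc)=\Tr_{F/K}(\Trd_{D'}(z'c))$ for all $c\in D'$. Since $z$ is orthogonal to $F$, we have
$\Trd_{D'}(z')=0$. So $z'$ is orthogonal in $D'$ to a quadratic extension $E$ of $F$. This is a
separable maximal subfield of $D$ orthogonal to $z$.
\end{proof}

To locate the square-central elements we use the exceptional isomorphism of types $A_3$ and $D_3$
\cite[\S15.D]{KMRT}. Let $U$ be a vector space of dimension $4$. The wedge product is a
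nondegenerate symmetric form on $\Lambda^2U$ with values in $\Lambda^4U$. The formula
$$\varphi(a)(u\wedge u')=au\wedge u'+u\wedge au'$$
defines a bijection from the traceless endomorphisms of $U$ to the skew-adjoint endomorphisms of
$\Lambda^2U$, and $\tr(\varphi(a)\varphi(b))=2\tr(ab)$. These data are equivariant under
${\rm PGL}(U)$, so they descend to $D$. We obtain a central simple algebra $\lambda^2D$ of degree
$6$, Brauer equivalent to $D\ot D$, with an orthogonal involution. We also obtain a bijection
$\varphi$ from the elements of reduced trace zero of $D$ to the skew elements of $\lambda^2D$.

Suppose that $D$ has exponent $4$. Then $\lambda^2D$ is not split, and its index divides $4$ and
$6$. Hence $\lambda^2D=\End_Q(V)$, where $Q$ is a quaternion division algebra and $V$ is a right
$Q$-vector space of dimension $3$. The involution is adjoint to a nondegenerate form $h$ on $V$
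that is skew-hermitian for the conjugation of $Q$ \cite[Theorem 4.2]{KMRT}. The assignment
$$z\mapsto h_z,\qquad h_z(v,w)=h(v,\varphi(z)w),$$
is a bijection from the elements of reduced trace zero to the hermitian forms on $V$. We put
$q_z(v)=h_z(v,v)$. This is a quadratic form of dimension $12$ over $K$. Diagonalizing $h_z$ gives
$q_z\cong\lan c_1,c_2,c_3\ran\ot N_Q$, where $c_i\in K$ and $N_Q$ is the norm form of $Q$.

\begin{theorem}\label{th:four}
Let $D$ have degree $4$, and let $z\in D$ have reduced trace zero.
\begin{enumerate}
\item If $D$ has exponent $2$, then $z$ is a commutator.
\item If $D$ has exponent $4$, then $z$ is a commutator if and only if $q_z$ is isotropic.
\end{enumerate}
In the second case, all elements of reduced trace zero are commutators if and only if the Pfister
form $\lan1,b\ran\ot\lan1,c\ran\ot N_Q$ is hyperbolic for all $b,c\in K^*$.
\end{theorem}

\begin{proof}
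1. By a theorem of Albert \cite[Theorem 16.1]{KMRT}, $D$ is a tensor product of two quaternion
algebras. Some nonzero pure quaternion of the first factor is orthogonal to $z$, and
Lemma \ref{le:square} applies.

2. Let $a\in D$ be nonzero with $\Trd(a)=0$. It is separable over $K$, hence diagonalizable over
an algebraic closure, say with eigenvalues $\mu_1,\ldots,\mu_4$. The eigenvalues of $\varphi(a)$ are
$\pm(\mu_1+\mu_j)$, for $j=2,3,4$. Four of these vanish exactly when the $\mu_i$ are
$\mu,\mu,-\mu,-\mu$ in some order. Thus $a$ is square-central if and only if $\varphi(a)$ has
rank $1$ over $Q$.\\
For $0\neq v\in V$, the endomorphism $r_v:w\mapsto v\,h(v,w)$ is skew and has rank $1$. Any
endomorphism with image $vQ$ can be written as $w\mapsto v\,h(v',w)$. It is skew if and only if
$v\,h(v',w)=v'h(v,w)$ for all $w$, which means that $v'\in vK$. So the square-central elements are
the elements $a=\varphi^{-1}(c\,r_v)$, with $c\in K^*$ and $v\neq0$. For these we have
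$$2\Trd(za)=c\,\Trd(\varphi(z)r_v)=c\,\Trd_Q(h(v,\varphi(z)v))=2c\,q_z(v).$$
Consequently $q_z$ is isotropic if and only if $z$ is orthogonal to a square-central element. In
that case $z$ is a commutator, by Lemma \ref{le:square}.\\
Conversely, assume that $z$ is a commutator, so that it is orthogonal to a maximal subfield $E$.
Let $K_1$ be the fixed field of a Sylow $2$-subgroup of the Galois group of the normal closure of
$E/K$. The degree of $K_1$ is odd, so $K_1\ot D$ is still a division algebra of exponent $4$. Its
subfield $K_1\ot E$ lies in a Galois extension of $K_1$ whose group is a $2$-group. It therefore
contains a quadratic extension of $K_1$, and with it a square-central element. Hence $q_z$ is
isotropic over $K_1$, and also over $K$ by Springer's theorem.

For the last statement, recall that every hermitian form on $V$ is some $h_z$. The degenerate ones
are isotropic. The others give, up to scalars, the forms $\lan1,b,c\ran\ot N_Q$. Such a form is a
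subform of dimension $12$ of the $16$-dimensional Pfister form in the statement, so it is isotropic
if and only if that Pfister form is hyperbolic.
\end{proof}

\begin{example}\rm
Let $K$ have transcendence degree at most $3$ over ${\mathbb C}$. By the Tsen--Lang theorem, all
quadratic forms of dimension greater than $8$ over $K$ are isotropic. Theorem \ref{th:four} shows
that there is no counterexample of degree $4$ over $K$. For $n=4$ and $k_0={\mathbb C}$, the number
of variables in Example \ref{ex:symbol} is thus the smallest possible.
\end{example}

\begin{remark}\rm
Let $p$ be a prime, and suppose that in all central division algebras of degree $p$ and
characteristic zero, the elements of reduced trace zero are commutators. We claim that every central
division algebra $A$ of degree $p$ over a field $k$ of characteristic $p$ is then cyclic.\\
Choose a complete discrete valuation ring ${\cal O}$ of characteristic zero with
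${\cal O}/p{\cal O}=k$, and lift $A$ to an Azumaya algebra ${\cal A}$ over ${\cal O}$. Then
${\cal A}[1/p]$ is a division algebra. Take $w\in{\cal A}$ with $\Trd(w)=1$. The element $z=1-pw$
has reduced trace zero, so it is orthogonal to a maximal subfield $E$. The ${\cal O}$-module
$E\cap{\cal A}$ is a direct summand of ${\cal A}$ of rank $p$, so its image in $A$ is a maximal
subfield. Since $z$ reduces to $1$, the trace of this subfield over $k$ vanishes identically, and
the subfield is purely inseparable. A division algebra of degree $p$ with a purely inseparable
maximal subfield is cyclic, by a theorem of Albert \cite[Chapter VII]{Albert}. This proves the claim.
\end{remark}

\end{document}
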